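\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{notation}{Notation}[section]
\newtheorem{definition}[notation]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[notation]{Theorem}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}[notation]{Lemma}
\newtheorem{corollary}[notation]{Corollary}
\newtheorem{proposition}[notation]{Proposition}
\newtheorem{fact}[notation]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{example}[notation]{Example}
\newtheorem{remark}[notation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Four}{Four}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
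\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\unu}{\underline{\nu}}
\newcommand{\Um}{U_q(\mathfrak{n}^-)}

\begin{document}
\title[Jantzen filtrations and transition matrices]{Jantzen filtrations of convolution products and the transition matrices from canonical bases to PBW bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathfrak g$ be a symmetric Kac--Moody Lie algebra and $R$ its quiver Hecke algebra over $\C$. We prove that the Jantzen filtration of a convolution product of arbitrary simple $R$-modules, defined by the order of vanishing of the R-matrix, coincides with the filtration given by the grading. The factors need not be real or cuspidal. Consequently, for every reduced word, the entries of the transition matrix from the canonical basis to the PBW basis are the generating functions of the Jantzen multiplicities of standard modules. This proves the conjecture of Fujita and Hernandez on monoidal Jantzen filtrations for symmetric quiver Hecke algebras, which they established for adapted words. The proof rests on a hard Lefschetz theorem for hyperbolic restriction to a non-isolated fixed locus, obtained by a partial Fourier transform.
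\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\begin{notation}
We put $\N=\Z_{\geq0}$. Quiver Hecke algebras and their modules are over $\C$ and are $\Z$-graded. The grading shift is $(qM)_k=M_{k-1}$. The letter $z$ denotes a variable of degree $2$.
\end{notation}

Let $\mathfrak g$ be a symmetric Kac--Moody Lie algebra, $\Um$ the negative part of its quantized enveloping algebra, and $\bB$ the canonical basis. Suppose for a moment that $\mathfrak g$ is of type $ADE$. Each reduced word $\bi$ of the longest element gives a PBW basis $\{F_\bi^\bd\}_\bd$, and we write
\[
b=\sum_\bd {}_\bi\zeta_\bd^b\,F_\bi^\bd\qquad(b\in\bB).
\]

\begin{fact}[{\cite[Corollary 10.7]{Lu1}, \cite[Theorem 4.17]{Ka}, \cite[Theorem 2]{Oy}}]
The coefficients ${}_\bi\zeta_\bd^b$ belong to $\N[q]$.
\end{fact}

Lusztig proved this for words adapted to a quiver, where the coefficients are local intersection cohomology polynomials. For arbitrary words, Kato and McNamara \cite{Ka,Mc} identified them with the graded multiplicities of simple modules $L_b$ in standard modules over the quiver Hecke algebra. Oya \cite{Oy}, using representations of the quantized function algebra, expressed them through the structure constants of the comultiplication. Fang and He \cite{FaHe} have recently related the canonical bases of tensor products and of the modified quantum group to the same kind of structure constants.

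For Kazhdan--Lusztig polynomials, the exponent of $q$ has a meaning that involves no grading. By the Jantzen conjecture, proved in \cite{BB}, it records the order of vanishing of a deformed intertwining operator. We ask whether this is also true for the ${}_\bi\zeta_\bd^b$, and more generally for all the structure constants of the comultiplication.

To state the question, let $M_1,\dots,M_r$ be simple modules over the quiver Hecke algebra and $a_1<\dots<a_r$ integers. Deform $M_k$ to a module $M_k(a_k)$ over $\C[z]$ by shifting its spectral parameter by $a_kz$. Up to a scalar there is a unique homogeneous intertwiner
\[
\br:M_1(a_1)\circ\dots\circ M_r(a_r)\longrightarrow M_r(a_r)\circ\dots\circ M_1(a_1)
\]
which is nonzero modulo $z$. It is the renormalized R-matrix of Kang, Kashiwara and Kim \cite{KKK}. The order of vanishing of $\br$ at $z=0$ defines the \emph{Jantzen filtration} $N=J^0N\supset J^1N\supset\cdots$ of $N=M_1\circ\dots\circ M_r$. Standard modules are a special case, in which the $M_k$ are powers of the root modules attached to $\bi$.

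\begin{fact}[Fujita--Hernandez \cite{FH}]\label{fact:FH}
If $\bi$ is adapted to a quiver, then the coefficient of $q^n$ in ${}_\bi\zeta_\bd^b$ is the multiplicity of $L_b$ in the $n$-th Jantzen layer of the standard module labelled by $\bd$.
\end{fact}

Fujita and Hernandez also define filtrations on products of root modules taken in any order. They show, for adapted words, that these filtrations recover the multiplication of the quantum unipotent coordinate ring, and they conjecture this for all reduced words. To our knowledge the non-adapted case has remained open.

Our main theorem holds for all simple modules. Let $\{b^*\}_{b\in\bB}$ be the dual canonical basis. Its structure constants are those of the comultiplication with respect to $\bB$.

\begin{introthm}\label{thm:A}
Let $b_1,\dots,b_r\in\bB$ and $N=L_{b_1}\circ\dots\circ L_{b_r}$. Write
\[
b_1^*\cdots b_r^*=\sum_{b\in\bB,\ n\in\Z}c_{b,n}\,q^n\,b^*,
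\]
and let $n_-$ be the least $n$ for which some $c_{b,n}$ is nonzero. Then, for all $n\in\N$,
\[
J^nN/J^{n+1}N\simeq\bigoplus_{b\in\bB}\bigl(q^{n+n_-}L_b\bigr)^{\oplus c_{b,n+n_-}}.
\]
Moreover, the filtration does not depend on the choice of $a_1<\dots<a_r$.
\end{introthm}

A more precise form is Theorem \ref{thm:main}. In particular all Jantzen layers are semisimple. When $r=2$ and one factor is real, the first and last layers were described by Kang, Kashiwara, Kim and Oh \cite{KKKO} in their proof of Leclerc's conjecture \cite{Le}. Theorem \ref{thm:A} describes every layer and needs no reality assumption. It also computes the degree of the R-matrix of any two simple modules from the dual canonical basis (Corollary \ref{cor:pair}).

\begin{introthm}\label{thm:B}
Fact \ref{fact:FH} and its extension to products of root modules in any order hold for every reduced word of every element of the Weyl group of $\mathfrak g$.
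\end{introthm}

See Theorem \ref{thm:PBW} for the full statement. This is the conjecture of \cite{FH} for symmetric quiver Hecke algebras. We prove nothing about its counterpart for quantum loop algebras of non-simply-laced type, or about non-symmetric quiver Hecke algebras.

We now describe the method. For an adapted word, a standard module is a stalk at a point whose transversal slice is contracted by a one-parameter group. The Jantzen filtration is then controlled by the hard Lefschetz theorem on the projectivized slice. This mechanism is the ``fundamental example'' of Bernstein and Lunts \cite{BL}. It was applied to Jantzen filtrations by Grojnowski \cite{Gr}, and it is the method of \cite{FH}, where hyperbolic localization \cite{Br} is also used; see \cite{Wi} for a related theory. No such point is available for a general product.

We work instead with the comultiplication itself, that is, with Lusztig's restriction functor, and we do not take stalks. The relevant one-parameter group fixes a whole subspace of the space of quiver representations, and it has both positive and negative weights. A Fourier transform in the negative directions makes the action contracting. Lusztig used Fourier transforms to reverse arrows \cite[Chapter 10]{Lu2}. Here only some matrix blocks of each arrow are reversed, which destroys the symmetry under the full group but keeps the one-parameter group. The two convolution products then become the costalk and the direct image along the fixed subspace, and the relative hard Lefschetz theorem applies to all simple modules at once.

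Section \ref{sec:pre1} fixes the algebraic setting, and Section \ref{sec:HL} proves the Lefschetz theorem. Section \ref{sec:pre2} recalls Lusztig's sheaves. Section \ref{sec:main} contains the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\section{Preliminaries I: the quiver Hecke algebras and the Jantzen filtrations}\label{sec:pre1}

\subsection{Definitions of $R(\nu)$ and the convolution products}

\begin{notation}
Let $\Gamma$ be a finite quiver without loops, with vertex set $I$ and with $h_{ij}$ arrows from $i$ to $j$. The Lie algebra $\mathfrak g$ has Cartan matrix $(\alpha_i,\alpha_j)=2\delta_{ij}-h_{ij}-h_{ji}$. For $\nu\in Q_+=\bigoplus_i\N\alpha_i$ of height $n$, let $I^\nu$ be the set of $\bj=(j_1,\dots,j_n)$ with $\sum_s\alpha_{j_s}=\nu$. Put
\[
Q_{ii}=0,\qquad Q_{ij}(u,v)=(v-u)^{h_{ij}}(u-v)^{h_{ji}}\quad(i\neq j).
\]
The transposition of $s$ and $s+1$ is $\sigma_s$. We write $\HOM$ for the graded space spanned by homogeneous homomorphisms.
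\end{notation}

\begin{definition}[\cite{KL,Ro}]
The quiver Hecke algebra $R(\nu)$ has generators $e(\bj)$ $(\bj\in I^\nu)$, $x_1,\dots,x_n$ and $\tau_1,\dots,\tau_{n-1}$. The $e(\bj)$ are orthogonal idempotents with sum $1$. The $x_s$ commute with each other and with the $e(\bj)$. The remaining relations are
\begin{gather*}
\tau_se(\bj)=e(\sigma_s\bj)\tau_s,\qquad \tau_s\tau_t=\tau_t\tau_s\quad(|s-t|>1),\\
\tau_s^2e(\bj)=Q_{j_s,j_{s+1}}(x_s,x_{s+1})e(\bj),\\
(\tau_sx_t-x_{\sigma_s(t)}\tau_s)e(\bj)=\delta_{j_s,j_{s+1}}(\delta_{t,s+1}-\delta_{t,s})e(\bj),
\end{gather*}
\begin{multline*}
(\tau_{s+1}\tau_s\tau_{s+1}-\tau_s\tau_{s+1}\tau_s)e(\bj)\\
=\delta_{j_s,j_{s+2}}\frac{Q_{j_s,j_{s+1}}(x_s,x_{s+1})-Q_{j_s,j_{s+1}}(x_{s+2},x_{s+1})}{x_s-x_{s+2}}e(\bj).
\end{multline*}
The degrees of $e(\bj)$, $x_s$ and $\tau_se(\bj)$ are $0$, $2$ and $-(\alpha_{j_s},\alpha_{j_{s+1}})$.
\end{definition}

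For $\unu=(\nu_1,\dots,\nu_r)$ with sum $\nu$, concatenation embeds $R(\unu)=\bigotimes_kR(\nu_k)$ in $R(\nu)$. Let $e(\unu)$ be the image of its unit. The right $R(\unu)$-module $R(\nu)e(\unu)$ is free, with a basis $\{\tau_ue(\unu)\}$ indexed by the shuffles $u$ of the $r$ blocks. The convolution product is
\[
M_1\circ\dots\circ M_r=R(\nu)e(\unu)\otimes_{R(\unu)}(M_1\boxtimes\dots\boxtimes M_r).
\]

\subsection{The canonical basis and the grading filtration}

Let $F_i$ $(i\in I)$ be the generators of $\Um$. Define $e_i'$ by $e_i'(1)=0$ and $e_i'(F_jv)=\delta_{ij}v+q^{-(\alpha_i,\alpha_j)}F_je_i'(v)$. We use the symmetric bilinear form with
\[
(1,1)=1,\qquad (F_iu,v)=(1-q^2)^{-1}(u,e_i'(v)).
\]
Let $\{b^*\}$ be the basis dual to $\bB$, and $\bB_\nu$ the set of elements of $\bB$ of weight $-\nu$.

\begin{fact}[{\cite{KL,Ro,VV}; see also \cite[Section 2]{KKKO}}]\label{fact:cat}
A finite-dimensional $R(\nu)$-module $M$ has a class $[M]\in\Um$ of weight $-\nu$, determined by $(F_{j_1}\cdots F_{j_n},[M])=\dim_qe(\bj)M$. The following hold.
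\begin{itemize}
\item[(i)] $[M\circ M']=[M][M']$.
\item[(ii)] The simple $R(\nu)$-modules are the $q^kL_b$ $(k\in\Z,\ b\in\bB_\nu)$, where $[L_b]=b^*$. They are finite-dimensional and absolutely simple as ungraded modules.
\item[(iii)] Let $P_b$ be the projective cover of $L_b$. Then $\HOM(P_b,P_{b'})$ lies in degrees $\geq0$, and its degree $0$ part has dimension $\delta_{b,b'}$.
\item[(iv)] Let $b_k\in\bB_{\nu_k}$ and $\kappa=\sum_{k<l}(\nu_k,\nu_l)$. If $b_1^*\cdots b_r^*=\sum_bc_b(q)b^*$, then $b_r^*\cdots b_1^*=q^{-\kappa}\sum_bc_b(q^{-1})b^*$.
\end{itemize}
\end{fact}

\begin{definition}\label{def:grading}
For a graded $R(\nu)$-module $M$, put $M_b=\HOM(P_b,M)$. The functor $M\mapsto\bigoplus_bM_b$ is an equivalence onto the graded modules over the algebra $\bigoplus_{b,b'}\HOM(P_b,P_{b'})$. By Fact \ref{fact:cat}(iii), there is therefore a unique submodule $M^{\geq n}\subset M$ with
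\[
(M^{\geq n})_b=\bigoplus_{k\geq n}(M_b)_k\qquad(b\in\bB_\nu).
\]
We call $\{M^{\geq n}\}_n$ the \emph{grading filtration}. If $M$ is finite-dimensional and $[M]=\sum c_{b,n}q^nb^*$, then $\dim(M_b)_n=c_{b,n}$ and
\begin{equation}\label{eq:layers}
M^{\geq n}/M^{\geq n+1}\simeq\bigoplus_b(q^nL_b)^{\oplus c_{b,n}}.
\end{equation}
\end{definition}

\subsection{The deformed products}

The relations of $R(\nu)$ are unchanged when all the $x_s$ are translated by the same central element. So for an $R(\nu)$-module $M$ and $a\in\Z$ we have an $R(\nu)[z]$-module $M(a)=M\otimes\C[z]$, on which $x_s$ acts by $x_s+az$ and the other generators act as before. Products of such modules are taken over $\C[z]$.

\begin{notation}\label{not:delta}
Fix $b_k\in\bB_{\nu_k}$ with $\nu_k\neq0$ $(1\leq k\leq r)$, and a strictly monotone sequence of integers $a_1,\dots,a_r$. Put $\nu=\sum_k\nu_k$, $M_k=L_{b_k}$ and
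\begin{gather*}
N=M_1\circ\dots\circ M_r,\qquad \widetilde M=M_1(a_1)\boxtimes\dots\boxtimes M_r(a_r),\\
\Delta=M_1(a_1)\circ\dots\circ M_r(a_r),\qquad \nabla=M_r(a_r)\circ\dots\circ M_1(a_1).
\end{gather*}
The modules $\Delta$ and $\nabla$ are free of finite rank over $\C[z]$, and $\Delta/z\Delta=N$. Let $n_-$ and $n_+$ be the least and the greatest exponent of $q$ in the expansion of $b_1^*\cdots b_r^*$ in the dual canonical basis.
\end{notation}

The following lemma is standard.

\begin{lemma}\label{lem:unique}
The $\C[z]$-module $\HOM_{R(\nu)[z]}(\Delta,\nabla)$ is free of rank at most one.
\end{lemma}

\begin{proof}
It is graded, torsion free and bounded below, so it suffices to bound its rank. Extend scalars to $K=\C(z)$. By adjunction, a homomorphism $\Delta_K\to\nabla_K$ is the same as an $R(\unu)$-homomorphism $\widetilde M_K\to e(\unu)\nabla_K$. The module $\widetilde M_K$ is absolutely simple, since it is the twist of an absolutely simple module by an automorphism.

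The $x_s$ are nilpotent on each $M_k$. Hence $x_s-a_kz$ is nilpotent on $\widetilde M_K$ when $s$ lies in the $k$-th block. Let $Y\subset\nabla_K$ be the joint generalized eigenspace of the $x_s$ for this sequence of eigenvalues. Every homomorphism from $\widetilde M_K$ has image in $Y$.

Filter $\nabla_K$ by the length of the shuffle $u$ in the basis $\{\tau_u\}$. This filtration is stable under the $x_s$. On the piece indexed by $u$, their eigenvalues form the shuffle by $u$ of the sequence $(a_rz,\dots,a_rz,\dots,a_1z,\dots,a_1z)$. As the $a_k$ are distinct, exactly one shuffle gives the required sequence. Thus $\dim_KY=\dim_K\widetilde M_K$. Any two nonzero homomorphisms are therefore isomorphisms onto $Y$, and they are proportional by Schur's lemma.
\end{proof}

The intertwiners of \cite{KKK} show that the rank is one. This also follows from the proof of Theorem \ref{thm:main}.

\begin{definition}
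Let $\br:\Delta\to\nabla$ be a homogeneous generator of $\HOM_{R(\nu)[z]}(\Delta,\nabla)$. It is nonzero modulo $z$, and every homogeneous homomorphism $\Delta\to\nabla$ is a scalar multiple of $z^m\br$ for some $m\in\N$. For $n\in\N$, let $J^nN$ be the image of $\br^{-1}(z^n\nabla)$ in $\Delta/z\Delta=N$. This is the \emph{Jantzen filtration}.
\end{definition}

\section{The hard Lefschetz theorem for hyperbolic restrictions}\label{sec:HL}

\subsection{Holonomic modules}

For a smooth complex quasi-projective variety $X$, let $D(X)$ be the bounded derived category of algebraic $\mathcal D$-modules with holonomic cohomology. We write $\cH^n$ for the cohomology functors, $\cH=\bigoplus_n\cH^n$, and $f^*,f_*,f^!,f_!$ for the usual operations. By the Riemann--Hilbert correspondence, $D(X)$ contains the constructible derived category with its perverse t-structure, compatibly with these operations \cite{HTT}. Equivariant categories $D_G(X)$ are defined by finite-dimensional approximations of $BG$, as in \cite{BL}.

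\begin{fact}[Mochizuki \cite{Mo}]\label{fact:Mo}
Let $f:X\to Y$ be a projective morphism, $\eta$ the class of a relatively ample line bundle, and $\cP$ a semisimple holonomic module on $X$. Then every $\cH^n(f_*\cP)$ is semisimple, and $\eta^n:\cH^{-n}(f_*\cP)\to\cH^n(f_*\cP)$ is an isomorphism for $n\geq0$.
\end{fact}

\begin{fact}[{\cite[Section 7]{KaLa}}]\label{fact:Four}
Let $\rho:V\to X$ be a vector bundle of rank $d$ with zero section $o$. Let $\rho'$ and $o'$ be the corresponding maps for the dual bundle $V^*$. The Fourier transform $\Four:D(V)\to D(V^*)$ is a t-exact equivalence, and there are isomorphisms of functors
\[
o'^{\,!}\circ\Four\simeq\rho_*[-d],\qquad \rho'_*\circ\Four\simeq o^![d].
\]
\end{fact}

Locally, $\rho_*$ and $o^!$ are the Koszul complexes of the fibre derivatives and of the fibre coordinates, and $\Four$ exchanges the two. Applied to the approximations of $BG$, Fact \ref{fact:Four} holds equally for equivariant vector bundles and equivariant categories.

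\begin{definition}\label{def:H}
Put $T=\C^\times$, so that $H_T^*(\mathrm{pt})=\C[z]$. Let $T$ act trivially on a smooth variety $B$, and let $\mathrm{pr}:B\times BT\to B$ be the projection. For $\cK\in D_T(B)$, put
\[
\HH(\cK)=\bigoplus_n\cH^n(\mathrm{pr}_*\cK).
\]
This is a graded $\C[z]$-module in the category of holonomic modules on $B$, and $\HH$ takes distinguished triangles to long exact sequences. For a simple holonomic module $\cS$ on $B$, put $\Psi_\cS(\cK)=\Hom(\cS,\HH(\cK))$.

We call $\cK$ \emph{split} if it is a finite direct sum of shifts of simple holonomic modules. Since $T$ is connected, these are pulled back from $B$. Hence $\HH(\cK)\simeq\cH(\cK)\otimes\C[z]$ for split $\cK$. In that case $\Psi_\cS(\cK)$ is free over $\C[z]$, and the degrees of its basis elements are the degrees in which $\cS$ occurs in $\cH(\cK)$.
\end{definition}

\begin{definition}
A degree $0$ homomorphism $\vartheta:A\to A'$ of free graded $\C[z]$-modules of finite rank is a \emph{Lefschetz map} if there are homogeneous bases $\{f_s\}$ of $A$ and $\{g_s\}$ of $A'$ such that
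\[
\deg f_s\geq0,\qquad\vartheta(f_s)=z^{\deg f_s}g_s\qquad\text{for all }s.
\]
\end{definition}

\subsection{The contracting case}

The next proposition is a relative form of the fundamental example of \cite{BL}.

\begin{proposition}\label{prop:contract}
Let $W$ be a finite-dimensional $T$-module whose weights are positive. Let $i:B\to B\times W$ be the zero section and $p:B\times W\to B$ the projection. Let $\cP$ be a $T$-equivariant semisimple holonomic module on $B\times W$ such that $i^!\cP$ and $p_*\cP$ are split. Then, for every simple $\cS$, the morphism $i^!\cP=p_*i_*i^!\cP\to p_*\cP$ induces a Lefschetz map
\[
\Psi_\cS(i^!\cP)\longrightarrow\Psi_\cS(p_*\cP).
\]
\end{proposition}

\begin{proof}
Let $j$ be the inclusion of $B\times(W\setminus\{0\})$, and put $C=\HH(p_*j_*j^*\cP)$.

\begin{claim}\label{cl:C}
Only finitely many $C^n$ are nonzero, and $z^n:C^{-1-n}\to C^{-1+n}$ is an isomorphism for all $n\geq0$.
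\end{claim}

\begin{proof}[Proof of Claim \ref{cl:C}]
We may assume that $W\neq0$. Choose coordinates $y_1,\dots,y_k$ on $W$ of weights $w_1,\dots,w_k$, and a common multiple $m>0$ of the weights. The map $(y_s)\mapsto(y_s^{m/w_s})$ is finite, and only the origin maps to the origin. It is equivariant if $T$ acts on the target with weight $m$. Its direct image is exact, preserves semisimplicity by Fact \ref{fact:Mo}, and does not change $C$. So we may assume that all weights equal $m$.

Now the subgroup $\mu_m\subset T$ acts trivially on $B\times W$, and $\cP$ is the direct sum of its $\mu_m$-isotypic parts. The direct image from $T$-equivariant to $T/\mu_m$-equivariant objects takes $\mu_m$-invariants. So only the invariant part contributes to $C$. Replacing $T$ by $T/\mu_m$, which rescales $z$, we may assume that $m=1$.

Then $T$ acts freely on $B\times(W\setminus\{0\})$, with quotient $B\times\mathbb P(W)$. The module $j^*\cP$ descends to $\overline\cP[1]$, where $\overline\cP$ is a semisimple holonomic module. If $\bar p:B\times\mathbb P(W)\to B$ is the projection, then
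\[
C^n=\cH^{n+1}(\bar p_*\overline\cP),
\]
and $z$ acts as $\pm c_1(\mathcal O(1))$. The claim follows from Fact \ref{fact:Mo}.
\end{proof}

Consider the triangle $i^!\cP\to p_*\cP\to p_*j_*j^*\cP\to$. The kernel of $\HH(i^!\cP)\to\HH(p_*\cP)$ is a quotient of a shift of $C$, so it is killed by a power of $z$. It is zero because $i^!\cP$ is split. Thus
\[
0\to\HH(i^!\cP)\to\HH(p_*\cP)\to C\to0
\]
is exact. Its middle term is semisimple in each degree, so it remains exact after applying $\Hom(\cS,-)$.

By the graded Smith normal form, there are homogeneous bases $\{f_s\}$ of $\Psi_\cS(i^!\cP)$ and $\{g_s\}$ of $\Psi_\cS(p_*\cP)$ with $f_s\mapsto z^{m_s}g_s$, where $m_s\in\N$. We must show that $\deg f_s=m_s$. We have
\[
\Hom(\cS,C)=\bigoplus_s\C[z]g_s/z^{m_s}\C[z]g_s.
\]
If $m_s\geq1$, the $s$-th summand lies in the degrees $\deg g_s,\deg g_s+2,\dots,\deg g_s+2m_s-2$. By Claim \ref{cl:C} these degrees are symmetric about $-1$. Hence $\deg g_s=-m_s$ and $\deg f_s=m_s$.

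Suppose that $m_s=0$, so that $\deg f_s=\deg g_s$. The functor $i^!$ is left t-exact, so $\deg f_s\geq0$. The functor $p_*$ is right t-exact because $p$ is affine, so $\deg g_s\leq0$. Hence $\deg f_s=0$.
\end{proof}

\subsection{The hyperbolic case}

Let $E=E^-\oplus E^0\oplus E^+$ be a finite-dimensional $T$-module, decomposed according to the signs of the weights. Put $d=\dim E^-$. Let $h_\pm:E^0\oplus E^\pm\to E$ be the inclusions and $\pi_\pm:E^0\oplus E^\pm\to E^0$ the projections. The two hyperbolic restrictions are
\begin{equation}\label{eq:res}
\Res^\pm=(\pi_\pm)_*\,h_\pm^!\,[\pm d]:D_T(E)\longrightarrow D_T(E^0).
\end{equation}

\begin{theorem}\label{thm:HL}
There is a morphism of functors $\vartheta:\Res^-\to\Res^+$ with the following property. Let $\cP$ be a $T$-equivariant semisimple holonomic module on $E$ such that $\Res^-\cP$ and $\Res^+\cP$ are split. Then, for every simple holonomic module $\cS$ on $E^0$,
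\[
\vartheta:\Psi_\cS(\Res^-\cP)\longrightarrow\Psi_\cS(\Res^+\cP)
\]
is a Lefschetz map.
\end{theorem}

\begin{proof}
Regard $\rho:E\to E^0\oplus E^+$ as an equivariant vector bundle with fibre $E^-$. Its zero section is $h_+$. The dual bundle is $E^0\times W$, where
\[
W=E^+\oplus(E^-)^*
\]
has only positive weights. Let $i$ and $p$ be as in Proposition \ref{prop:contract} with $B=E^0$, and let $k:E^0\to E^0\oplus E^+$ be the inclusion. In the notation of Fact \ref{fact:Four}, we have $i=o'\circ k$ and $p=\pi_+\circ\rho'$. Since $\rho^{-1}(E^0)=E^0\oplus E^-$, Fact \ref{fact:Four} and base change give
\begin{align*}
i^!\circ\Four&\simeq k^!\rho_*[-d]\simeq(\pi_-)_*h_-^![-d]=\Res^-,\\
p_*\circ\Four&\simeq(\pi_+)_*h_+^![d]=\Res^+.
\end{align*}
Let $\vartheta$ be induced by $i^!\to p_*$. As $\Four$ is a t-exact equivalence, $\Four(\cP)$ is an equivariant semisimple holonomic module. Proposition \ref{prop:contract} applied to it gives the result.
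\end{proof}

\begin{remark}
The module $\cP$ need not be monodromic along $E^-$, so $\Four(\cP)$ may be irregular even if $\cP$ is regular. This is why we use Fact \ref{fact:Mo} for all semisimple holonomic modules.
\end{remark}

\section{Preliminaries II: Lusztig's sheaves}\label{sec:pre2}

\subsection{The geometric realization of $R(\nu)$}

Let $V$ be an $I$-graded vector space of dimension vector $\nu$. Put $G=\prod_iGL(V_i)$, and let $E$ be the space of representations of $\Gamma$ on $V$. For $\bj\in I^\nu$, let $X_\bj$ be the smooth variety of pairs consisting of a point of $E$ and a complete flag of subrepresentations of type $\bj$. The projection $\rho_\bj:X_\bj\to E$ is projective. Put
\[
\cL_\nu=\bigoplus_{\bj\in I^\nu}(\rho_\bj)_*\C_{X_\bj}[\dim X_\bj]\in D_G(E).
\]

Given $\unu$, choose a decomposition $V=\bigoplus_kV^{(k)}$ with $V^{(k)}$ of dimension vector $\nu_k$. Let $G^0\subset G$ and $E^0\subset E$ be the block diagonal parts, and put
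\[
\cL^0=\cL_{\nu_1}\boxtimes\dots\boxtimes\cL_{\nu_r}\in D_{G^0}(E^0).
\]
An ordering of the blocks gives a flag in $V$. Let $G^\flat\subset G$ and $E^\flat\subset E$ be the block triangular parts which preserve it, with inclusion $h:E^\flat\to E$ and projection $\pi:E^\flat\to E^0$. Lusztig's functor $\Ind:D_{G^0}(E^0)\to D_G(E)$ is, up to a shift, the composite of $\pi^*$, the equivalence $D_{G^\flat}(E^\flat)\simeq D_G(G\times^{G^\flat}E^\flat)$, and the direct image along the proper map $G\times^{G^\flat}E^\flat\to E$.

\begin{fact}[{\cite{VV}, \cite[Section 5]{Ro}}]\label{fact:VV}
\leavevmode
\begin{itemize}
\item[(i)] The groups $\Ext^*_G((\rho_\bj)_*\C,(\rho_{\bj'})_*\C)$ vanish in odd degrees. They are the equivariant Borel--Moore homology groups of $X_\bj\times_EX_{\bj'}$, and
\[
R(\nu)\simeq\Ext_G^*(\cL_\nu,\cL_\nu)
\]
as graded algebras. The element $e(\bj)$ is the projection to the $\bj$-th summand. Up to signs, $x_s$ is the first Chern class of the $s$-th tautological line bundle, and $\tau_se(\bj)$ is the fundamental class of a closed $G$-stable subvariety of $X_\bj\times_EX_{\sigma_s\bj}$.
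\item[(ii)] The complex $\cL_\nu$ is Verdier self-dual. It is a direct sum of shifts of simple perverse sheaves $\cP_b$ $(b\in\bB_\nu)$, all of which occur. We have
\[
L_b\simeq\Hom(\cP_b,\cH(\cL_\nu)),\qquad P_b\simeq\Ext_G^*(\cP_b,\cL_\nu).
\]
\item[(iii)] For the ordering $\unu$, the complex $\Ind\cL^0$ is the summand of $\cL_\nu$ cut out by $e(\unu)$. The map which $\Ind$ induces on $\Ext$-algebras is the concatenation map $R(\unu)\to R(\nu)$.
\end{itemize}
\end{fact}

The shifts in $\cL_\nu$ serve only to fix the grading. All morphisms between the unshifted complexes have even degree, so no Koszul signs enter below.

\begin{lemma}\label{lem:yoneda}
Let $\Phi$ be an additive graded functor on $D_G(E)$, with $\Ext_G^*$ as morphisms and with values in graded $\C[z]$-modules. Then $\Phi(\cL_\nu)$ is an $R(\nu)[z]$-module, and $\Phi(\cL_\nu)_b\simeq\Phi(\cP_b)$, naturally in $\Phi$.
\end{lemma}

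\begin{proof}
The natural map
\[
\Phi(\cK)\to\HOM_{R(\nu)}\bigl(\Ext^*_G(\cK,\cL_\nu),\Phi(\cL_\nu)\bigr)
\]
is bijective for $\cK=\cL_\nu$. Hence it is bijective for every summand of a shift of $\cL_\nu$, in particular for $\cK=\cP_b$.
\end{proof}

\subsection{The restriction functor}

\begin{lemma}\label{lem:res}
Put $\cK=\pi_*h^!\cL_\nu\in D_{G^0}(E^0)$, for the ordering $\unu$ of the blocks.
\begin{itemize}
\item[(i)] $\cK$ is a finite direct sum of shifts of summands of $\cL^0$.
\item[(ii)] Up to a grading shift, $\Ext_{G^0}^*(\cL^0,\cK)\simeq R(\nu)e(\unu)$ as $(R(\nu),R(\unu))$-bimodules.
\end{itemize}
\end{lemma}

\begin{proof}
(i) This is the equivariant form of \cite[9.2.4]{Lu2}. By Verdier duality it suffices to treat $\pi_!h^*(\rho_\bj)_!\C$, and by iteration we may take $r=2$. As shown there, $\rho_\bj^{-1}(E^\flat)$ is stratified by the relative position of the two flags. Each stratum is $G^0$-stable and is a bundle of affine spaces over a product $X_{\bj_1}\times X_{\bj_2}$. So our complex is an iterated extension of even shifts of complexes $(\rho_{\bj_1})_!\C\boxtimes(\rho_{\bj_2})_!\C$. By Fact \ref{fact:VV}(i) there are no morphisms of odd degree between these, so all the extensions split in $D_{G^0}(E^0)$.

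(ii) Up to grading shifts, we have isomorphisms
\begin{align*}
\Ext_G^*(\Ind\cL^0,\cL_\nu)&\simeq\Ext_{G^\flat}^*(\pi^*\cL^0,h^!\cL_\nu)\\
&\simeq\Ext_{G^0}^*(\pi^*\cL^0,h^!\cL_\nu)\simeq\Ext_{G^0}^*(\cL^0,\cK),
\end{align*}
natural in both arguments. The first and last are adjunctions. The middle one holds because $G^\flat/G^0$ is an affine space. The left-hand side is $R(\nu)e(\unu)$ by Fact \ref{fact:VV}(iii).
\end{proof}

\section{The Jantzen filtrations and the transition matrices}\label{sec:main}

\subsection{The main theorem}

We use Notation \ref{not:delta}.

\begin{theorem}\label{thm:main}
For every $b\in\bB_\nu$, there are homogeneous $\C[z]$-bases $\{f_s\}$ of $\Delta_b$ and $\{g_s\}$ of $\nabla_b$ such that
\begin{equation}\label{eq:main}
\br(f_s)=z^{\deg f_s-n_-}g_s.
\end{equation}
In particular, $\br$ is an isomorphism after inverting $z$, and
\[
J^nN=N^{\geq n+n_-}\qquad\text{for all }n\in\N.
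\]
\end{theorem}

Together with \eqref{eq:layers}, this gives Theorem \ref{thm:A}.

\subsection{Proof of the main theorem}

Let $\lambda:T\to G$ act on $V^{(k)}$ by the scalar $t^{\varepsilon a_k}$, where $\varepsilon\in\{\pm1\}$. Its image is central in $G^0$, and its fixed subspace in $E$ is $E^0$. Since the $a_k$ are strictly monotone, $E^0\oplus E^-$ and $E^0\oplus E^+$ are the spaces $E^\flat$ for the orderings $(\nu_1,\dots,\nu_r)$ and $(\nu_r,\dots,\nu_1)$, in some order. Choose $\varepsilon$ so that $E^0\oplus E^-$ corresponds to $(\nu_1,\dots,\nu_r)$.

We regard $G$-equivariant and $G^0$-equivariant objects as $T$-equivariant ones through $\lambda$. Put
\[
\cS=\cP_{b_1}\boxtimes\dots\boxtimes\cP_{b_r},\qquad\Phi^\pm=\Psi_\cS\circ\Res^\pm,
\]
with $\Res^\pm$ as in \eqref{eq:res}.

\begin{claim}\label{cl:aff}
After replacing $z$ by $-z$ if necessary, $\Psi_\cS(\cL^0)\simeq\widetilde M$ as $R(\unu)[z]$-modules.
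\end{claim}

\begin{proof}
The complex $\cL^0$ is a direct image from the disjoint union $X$ of the varieties $\prod_kX_{\bj_k}$. The group $T$ acts trivially on $X$, because it acts on each $V^{(k)}$ by scalars. Hence, as a $T$-equivariant object, $\cL^0$ is pulled back from $E^0$. This gives
\[
\Ext_T^*(\cL^0,\cL^0)=\Ext^*(\cL^0,\cL^0)\otimes\C[z],\qquad\HH(\cL^0)=\cH(\cL^0)\otimes\C[z],
\]
and the first acts on the second factor by factor. By Fact \ref{fact:VV}(ii),
\[
\Psi_\cS(\cL^0)=(M_1\boxtimes\dots\boxtimes M_r)\otimes\C[z].
\]

It remains to compute the restriction map $R(\unu)\to\Ext_T^*(\cL^0,\cL^0)$ on generators. For $y\in R(\unu)$, let $\bar y$ be its non-equivariant image, through which $y$ acts on $M_1\boxtimes\dots\boxtimes M_r$. Up to sign, the elements $e(\bj)$ and $\tau_se(\bj)$ are fundamental classes of closed subvarieties of $X\times_{E^0}X$. As $T$ acts trivially on this space, each such element $y$ restricts to $\bar y\otimes1$.

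If $s$ lies in the $k$-th block, then $T$ acts on the $s$-th tautological line bundle with weight $\varepsilon a_k$. So $x_s$ restricts to $\bar x_s\otimes1\pm1\otimes a_kz$, with a sign independent of $s$ and $k$. This is the action which defines $\widetilde M$.
\end{proof}

\begin{claim}\label{cl:ind}
There are integers $c,c'$ such that $\Phi^-(\cL_\nu)\simeq q^c\Delta$ and $\Phi^+(\cL_\nu)\simeq q^{c'}\nabla$ as $R(\nu)[z]$-modules.
\end{claim}

\begin{proof}
For $\cK\in D_{G^0}(E^0)$, consider the evaluation map
\[
\Ext_{G^0}^*(\cL^0,\cK)\otimes_{R(\unu)}\Psi_\cS(\cL^0)\longrightarrow\Psi_\cS(\cK).
\]
It is $\C[z]$-linear and natural in $\cK$, and it is bijective for $\cK=\cL^0$. Hence it is bijective for $\cK=\Res^-\cL_\nu$, by Lemma \ref{lem:res}(i). By naturality it is then $R(\nu)$-linear. By Lemma \ref{lem:res}(ii) and Claim \ref{cl:aff}, its source is a shift of
\[
R(\nu)e(\unu)\otimes_{R(\unu)}\widetilde M=\Delta.
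\]
The same argument for the opposite ordering of the blocks gives the statement for $\Phi^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The morphism $\vartheta$ of Theorem \ref{thm:HL} is natural on $D_T(E)$. So it gives an $R(\nu)[z]$-homomorphism $\Phi^-(\cL_\nu)\to\Phi^+(\cL_\nu)$, that is, by Claim \ref{cl:ind}, a homogeneous homomorphism
\[
\vartheta:\Delta\longrightarrow\nabla.
\]
By Lemma \ref{lem:yoneda}, the map which it induces from $q^c\Delta_b$ to $q^{c'}\nabla_b$ is
\[
\vartheta:\Psi_\cS(\Res^-\cP_b)\longrightarrow\Psi_\cS(\Res^+\cP_b).
\]
The sheaf $\cP_b$ is simple and $T$-equivariant. The complexes $\Res^\pm\cP_b$ are split, by Lemma \ref{lem:res}(i) and Fact \ref{fact:VV}(ii). So this is a Lefschetz map by Theorem \ref{thm:HL}. In terms of the grading of $\Delta$, there are homogeneous bases $\{f_s\}$ of $\Delta_b$ and $\{g_s\}$ of $\nabla_b$ with
\[
\vartheta(f_s)=z^{\deg f_s+c}g_s.
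\]
The constant $c$ does not depend on $b$.

The images of the $f_s$ form a basis of $N_b=\Delta_b/z\Delta_b$. So the least value of $\deg f_s$, over all $b$ and $s$, is $n_-$. It follows that $\vartheta$ is divisible by $z^{n_-+c}$ and by no higher power of $z$. By Lemma \ref{lem:unique}, $z^{-n_--c}\vartheta$ is a nonzero scalar multiple of $\br$. Rescaling the $g_s$ gives \eqref{eq:main}.

Finally, the functor $M\mapsto M_b$ is exact, so $(J^nN)_b$ is the image in $N_b$ of
\[
\{f\in\Delta_b\mid\br(f)\in z^n\nabla_b\}=\bigoplus_sz^{\max(0,\;n+n_--\deg f_s)}\,\C[z]f_s.
\]
This image is spanned by the $f_s$ with $\deg f_s\geq n+n_-$, so it equals $(N^{\geq n+n_-})_b$. As this holds for every $b$, the two submodules are equal.
\end{proof}

\subsection{The transition matrices}

Let $\bi=(i_1,\dots,i_l)$ be a reduced word of any element of the Weyl group. With Lusztig's symmetries $T''_{i,1}$, put for $\bd\in\N^l$
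\begin{gather*}
F_\bi^\bd=F_{i_1}^{(d_1)}\,T''_{i_1,1}(F_{i_2}^{(d_2)})\cdots T''_{i_1,1}\cdots T''_{i_{l-1},1}(F_{i_l}^{(d_l)}),\\
\widetilde F_\bi^\bd=F_\bi^\bd/(F_\bi^\bd,F_\bi^\bd),\qquad{}_\bi\zeta_\bd^b=(b,\widetilde F_\bi^\bd).
\end{gather*}
Let $\mathbf e_1,\dots,\mathbf e_l$ be the standard basis of $\Z^l$.

\begin{fact}[{\cite[38.2.3]{Lu2}, \cite[Section 4]{Ki}}]\label{fact:PBW}
The $F_\bi^\bd$ are pairwise orthogonal, and
\[
\widetilde F_\bi^\bd=\widetilde F_\bi^{d_1\mathbf e_1}\cdots\widetilde F_\bi^{d_l\mathbf e_l}.
\]
Each $\widetilde F_\bi^{d\mathbf e_k}$ belongs to the dual canonical basis and equals $(\widetilde F_\bi^{\mathbf e_k})^d$ up to a power of $q$. For every $\bd$ there is $b(\bd)\in\bB$ with $\widetilde F_\bi^\bd\in b(\bd)^*+\sum_bq\Z[q]\,b^*$.
\end{fact}

By orthogonality, ${}_\bi\zeta_\bd^b$ agrees with the coefficient in the introduction when $\mathfrak g$ is of type $ADE$ and $\bi$ is a word of the longest element.

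Let $S_k$ be the simple module with class $\widetilde F_\bi^{\mathbf e_k}$, called a root module. Let $M_k$ be the simple module with class $\widetilde F_\bi^{d_k\mathbf e_k}$, which is a shift of $S_k^{\circ d_k}$. The \emph{standard module} is
\[
N(\bd)=M_1\circ\dots\circ M_l,
\]
where the factors with $d_k=0$ are omitted. We take $a_k=k$, and define $\Delta$, $\nabla$ and the Jantzen filtration accordingly.

\begin{definition}[\cite{FH}]
Let $\epsilon=(\epsilon_1,\dots,\epsilon_m)$ be a sequence in which each $k\in\{1,\dots,l\}$ occurs $d_k$ times. Put
\[
S(\epsilon)=S_{\epsilon_1}\circ\dots\circ S_{\epsilon_m},\qquad\widetilde S(\epsilon)=S_{\epsilon_1}(\epsilon_1)\circ\dots\circ S_{\epsilon_m}(\epsilon_m).
\]
For the increasing and the decreasing arrangement of $\epsilon$, the module $\widetilde S(\epsilon)$ is a shift of $\Delta$ and of $\nabla$ respectively. Exchanging adjacent factors by R-matrices gives a homogeneous isomorphism $\widetilde S(\epsilon)[z^{-1}]\simeq\Delta[z^{-1}]$. Through this isomorphism and through $\br$, regard $\widetilde S(\epsilon)$ and $\nabla$ as lattices in $\Delta[z^{-1}]$. Put
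\[
\mathcal G^n=\sum_{k\in\Z}\bigl(z^k\Delta\cap z^{n-k}\nabla\bigr)\qquad(n\in\Z).
\]
The \emph{monoidal Jantzen filtration} $G^nS(\epsilon)$ is the image of $\widetilde S(\epsilon)\cap\mathcal G^n$ in $S(\epsilon)$. Multiplying the isomorphism by a power of $z$ only shifts its numbering.
\end{definition}

In the next statement, $[M:L_b]$ is the multiplicity after forgetting the grading.

\begin{theorem}\label{thm:PBW}
Let $\bi$ be any reduced word.
\begin{itemize}
\item[(i)] The layers of the Jantzen filtration of $N(\bd)$ are semisimple, and
\[
{}_\bi\zeta_\bd^b=\sum_{n\geq0}\bigl[J^nN(\bd)/J^{n+1}N(\bd):L_b\bigr]\,q^n\qquad(b\in\bB).
\]
\item[(ii)] For every $\epsilon$ there is an integer $c$ such that $G^nS(\epsilon)=S(\epsilon)^{\geq n+c}$ for all $n$. In particular the layers are semisimple, and
\[
\sum_{n,b}\bigl[G^nS(\epsilon)/G^{n+1}S(\epsilon):L_b\bigr]\,q^n\,b^*=q^{-c}\,\widetilde F_\bi^{\mathbf e_{\epsilon_1}}\cdots\widetilde F_\bi^{\mathbf e_{\epsilon_m}}.
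\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) By Facts \ref{fact:cat} and \ref{fact:PBW}, we have $[N(\bd)]=\widetilde F_\bi^\bd=\sum_b{}_\bi\zeta_\bd^b\,b^*$ and $n_-=0$. Apply Theorem \ref{thm:main} and \eqref{eq:layers}.

(ii) Fix $b$, take the basis $\{f_s\}$ of Theorem \ref{thm:main}, and put $m_s=\deg f_s$. The lattice $\nabla_b$ has the basis $\{z^{-m_s}f_s\}$. Therefore
\[
(z^k\Delta\cap z^{n-k}\nabla)_b=\bigoplus_sz^{\max(k,\;n-k-m_s)}\,\C[z]f_s.
\]
The minimum of $\max(k,n-k-m_s)$ over $k\in\Z$ is $\lceil(n-m_s)/2\rceil$. So $(\mathcal G^n)_b$ is spanned by the $z^if_s$ with $2i+m_s\geq n$. This says that
\[
\mathcal G^n=\Delta[z^{-1}]^{\geq n}.
\]
The embedding of $\widetilde S(\epsilon)$ in $\Delta[z^{-1}]$ is homogeneous, say of degree $-c$. Hence $\widetilde S(\epsilon)\cap\mathcal G^n=\widetilde S(\epsilon)^{\geq n+c}$, and its image modulo $z$ is $S(\epsilon)^{\geq n+c}$. The formula follows from \eqref{eq:layers} and Fact \ref{fact:cat}(i).
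\end{proof}

Part (ii) says that, up to the normalizing powers of $q$, the deformed multiplication which the filtrations define is the multiplication of $\Um$. In particular it is associative, as conjectured in \cite{FH}. This proves Theorem \ref{thm:B}.

\begin{remark}
In finite type, part (i) turns the formula for ${}_\bi\zeta_\bd^b$ in \cite[Appendix]{Oy} into a formula for Jantzen multiplicities. The layers can be far from multiplicity free. In type $A$ the coefficients of $q$ include the Kazhdan--Lusztig $\mu$-coefficients of symmetric groups, which grow at least exponentially with the rank \cite{GLTV}.
\end{remark}

\subsection{Products of arbitrary dual canonical basis elements}

We return to Notation \ref{not:delta}. Put $\kappa=\sum_{k<l}(\nu_k,\nu_l)$. By \eqref{eq:main}, $g_s$ has degree $\deg\br+2n_--\deg f_s$. On the other hand, by Fact \ref{fact:cat}(iv), the degrees of the $g_s$ are the numbers $-\kappa-\deg f_s$, in some order. Hence
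\begin{equation}\label{eq:degree}
\deg\br=-2n_--\kappa.
\end{equation}

For $r=2$ and $(a_1,a_2)=(1,0)$, the reduction of $\br$ modulo $z$ is the R-matrix $\br_{M_1,M_2}$ of \cite{KKK}. Following \cite{KKKO}, its degree is denoted by $\Lambda(M_1,M_2)$, and $\mathfrak d(M_1,M_2)=\frac12(\Lambda(M_1,M_2)+\Lambda(M_2,M_1))$.

\begin{corollary}\label{cor:pair}
Let $M_1=L_{b_1}$ and $M_2=L_{b_2}$ be arbitrary simple modules, and let $N=M_1\circ M_2$.
\begin{itemize}
\item[(i)] The image of $\br_{M_1,M_2}$ is semisimple. Up to a shift it is $N/N^{\geq n_-+1}$.
\item[(ii)] $\Lambda(M_1,M_2)=-2n_--(\nu_1,\nu_2)$ and $\mathfrak d(M_1,M_2)=n_+-n_-$.
\item[(iii)] $\br_{M_1,M_2}$ is an isomorphism if and only if $b_1^*b_2^*$ is a power of $q$ times a sum of dual canonical basis elements. In that case $N$ is semisimple.
\end{itemize}
\end{corollary}

\begin{proof}
The kernel of $\br_{M_1,M_2}$ is $J^1N=N^{\geq n_-+1}$. This gives (i) and (iii). The first formula in (ii) is \eqref{eq:degree}. By Fact \ref{fact:cat}(iv), the least exponent in $b_2^*b_1^*$ is $-n_+-(\nu_1,\nu_2)$. So $\Lambda(M_2,M_1)=2n_++(\nu_1,\nu_2)$, which gives the second formula.
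\end{pro\of}

Our last statement involves only the dual canonical basis. We now indicate the dependence of $n_\pm$ on the factors.

\begin{corollary}
For any $b_1,\dots,b_r\in\bB$,
\[
n_-(b_1,\dots,b_r)\geq\sum_{k<l}n_-(b_k,b_l),\qquad n_+(b_1,\dots,b_r)\leq\sum_{k<l}n_+(b_k,b_l).
\]
In particular, if each product $b_k^*b_l^*$ $(k<l)$ involves a single power of $q$, then so does $b_1^*\cdots b_r^*$.
\end{corollary}

\begin{proof}
Factors equal to $1$ may be omitted. Reverse the order of the factors of $\Delta$ by $\binom r2$ exchanges of adjacent factors, using the map $\br$ of each pair. These maps are injective, so their composite is a nonzero multiple of $z^m\br$ for some $m\in\N$. Comparing degrees by \eqref{eq:degree} gives
\[
m=n_-(b_1,\dots,b_r)-\sum_{k<l}n_-(b_k,b_l).
\]
This is the first inequality. The second follows from the first for the reversed sequence, by Fact \ref{fact:cat}(iv).
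\end{proof}

\begin{example}
Let $\Gamma$ have two vertices joined by three arrows. Let $M$ and $L'$ be the one-dimensional modules with characters $(12)$ and $(1212)$, and let $L''$ be the simple module with character $(q+q^{-1})^2(1122)$. The six shuffles of $(12)$ with itself give
\[
[M\circ M]=(1+q^2)[L']+q[L''].
\]
So $M$ is not real, and it is not a root module for any reduced word. By Theorem \ref{thm:main}, the Jantzen layers of $M\circ M$ are $L'$, $qL''$ and $q^2L'$, and $\mathfrak d(M,M)=2$.
\end{example}

\end{document}
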